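\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lie}{\mathcal{L}}

\begin{document}

\title{Local Marked Length Spectrum Rigidity for Amalgams in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that thick negatively curved amalgams of any dimension are locally marked length spectrum rigid. That is, two nearby piecewise Riemannian locally CAT($-1$) metrics that give the same length to every closed geodesic differ by an isometry isotopic to the identity. The class includes simple, thick P-manifolds of all dimensions and compact quotients of thick hyperbolic buildings. We make no assumption on pinching, on the dihedral angles, or on smoothness across the walls. The result extends the rigidity theorems of Croke--Sharafutdinov and Guillarmou--Lefeuvre to spaces whose geodesics branch.
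\end{abstract}

\section{Introduction}

In dimension at least three, the fundamental group of a closed hyperbolic manifold determines its metric. Once the curvature is allowed to vary, there is an infinite-dimensional space of metrics to tell apart, and the natural coordinates on this space are the lengths of closed geodesics.

\begin{definition}[Marked length spectrum]
Let $(X,g)$ be a compact locally CAT($-1$) space. Its \emph{marked length spectrum} is the function $\ell_g$ that sends a nontrivial conjugacy class of $\pi_1(X)$ to the length of its closed geodesic.
\end{definition}

We study this invariant for spaces made by gluing manifolds with corners along their faces. Let $L$ be a finite simplicial complex with vertex set $J$, all of whose maximal simplices have $k\le n$ vertices. For $\sigma\in L\cup\{\varnothing\}$, consider the \emph{orthant} $O_\sigma=\R^{n-k}\times[0,\infty)^\sigma\subset\R^{n-k}\times\R^J$, and let $O_L$ be the union of these orthants. When $k=0$, this union is $\R^n$.

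\begin{definition}[Thick amalgam]
An \emph{$n$-dimensional amalgam} is a compact connected Hausdorff space $X$ in which every point is the origin of a chart onto a neighborhood of $0$ in some $O_L$. The transition maps are required, locally, to take orthants diffeomorphically to orthants. We call $k$ the \emph{codimension} of the point. The amalgam is \emph{thick} if $L$ has at least three vertices whenever $k=1$, and is connected whenever $k\ge2$.
\end{definition}

Cutting $X$ along the points of positive codimension leaves finitely many compact manifolds with corners, the \emph{chambers}. The components of the set of points of codimension one are the \emph{walls}, and the half-spaces that meet at a point of a wall are its \emph{pages}. We write $Z$ for the set of points of codimension at least two.

Closed manifolds are thick amalgams without walls. The simple, thick P-manifolds of Lafont \cite{Laf}, in any dimension, are thick amalgams with $Z=\varnothing$. Examples with $Z\ne\varnothing$ include compact quotients of thick hyperbolic buildings, and pure simplicial complexes with connected links in which every codimension one simplex lies in at least three top simplices.

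Let $\M$ be the set of locally CAT($-1$) metrics on $X$ that are Riemannian on each chamber, with totally geodesic faces (see Section \ref{sec:class}). Our main result is the following.

\begin{theorem}\label{main}
For each $n\ge2$ there is an integer $K$ with the following property. Let $X$ be a thick $n$-dimensional amalgam and let $g\in\M$. There is $\eps>0$ such that, if $g'\in\M$ satisfies $\|g'-g\|_{C^K}<\eps$ and $\ell_{g'}=\ell_g$, then there is an isometry $(X,g)\to(X,g')$ isotopic to the identity.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be a thick amalgam of dimension at least two, and give $\M$ the $C^\infty$ topology.
\begin{enumerate}
\item Up to isometry, at most countably many metrics in $\M$ have a given marked length spectrum, and only finitely many of them lie in a given compact subset of $\M$.
\item If the set of lengths of closed geodesics is constant along a continuous path in $\M$, then all metrics on the path are isometric.
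\end{enumerate}
\end{corollary}

Burns and Katok \cite{BK} conjectured that the marked length spectrum determines a closed negatively curved manifold. Otal \cite{O90} and Croke \cite{Cr} proved this for surfaces, and Hamenst\"adt \cite{Ham} proved it when one metric is locally symmetric. For general metrics in higher dimensions, Croke and Sharafutdinov \cite{CS}, extending work of Guillemin and Kazhdan \cite{GK}, ruled out isospectral deformations. Guillarmou and Lefeuvre \cite{GL} then proved local rigidity. When $X$ is a manifold, Theorem \ref{main} is their theorem in negative curvature, and our argument gives a proof of it without microlocal analysis.

For singular spaces, the known results in variable curvature concern dimension at most two. They cover surfaces with cone points \cite{HP,Con}, one-dimensional spaces \cite{CL1}, and certain metrics on quotients of Fuchsian buildings \cite{CL2}. Wu \cite{Wu} treated simple, thick surface amalgams whose metrics are smooth across the gluing curves, by patching together the isometries of Otal's theorem. We know of no earlier rigidity statement, even for deformations, for branched spaces of variable curvature in dimension three or more. Unlike the two-dimensional results just quoted, Theorem \ref{main} is local. We do not prove the global statement, which contains the Burns--Katok conjecture.

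The method of \cite{GL} needs a smooth Anosov flow and a regular solenoidal gauge. On an amalgam, geodesics branch at the walls and can bend along $Z$, and the elliptic equation for that gauge has singular solutions at the corners. We use the branching instead. Three pages at a wall force the difference of the two Busemann functions to be almost invariant under reflection in the wall. This turns the problem into an approximate transport equation for the billiard flow in each chamber.

Several tools come from earlier work. The passage from lengths to cross ratios is Otal's \cite{O92}, and the resulting comparison of Busemann functions is used systematically by Biswas \cite{Bi}. The frequency-by-frequency use of the Pestov identity is due to Guillemin--Kazhdan \cite{GK} and Paternain--Salo--Uhlmann \cite{PSU}. Pestov identities for reflected rays appear in \cite{IP}, and the Liouville measure of a branching geodesic flow in \cite{BB}. Absorbing a quadratic error by interpolation is the strategy of \cite{CDS,GL}.

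\medskip
\noindent\textbf{Outline of the Paper.} In Section \ref{sec:prelim}, we define $\M$, describe its geodesics, and recall the facts we need about visual boundaries and the Pestov identity. In Section \ref{sec:transport}, we show that if $g'$ is $\eps$-close to $g$ and has the same marked length spectrum, then the difference of their Busemann functions is given by a vector field, up to an error $\eps^{1+a}$. In Section \ref{sec:iteration}, we use this field to move $g'$ much closer to $g$, and we iterate. The Appendix contains two lemmas about smooth functions on unions of orthants.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a thick amalgam of dimension $n\ge2$, $\wt X$ is its universal cover, and $\Gamma=\pi_1(X)$.

\subsection{The class of metrics $\M$}\label{sec:class}

We say $g\in\M$ if the following hold:
\begin{enumerate}
\item $g$ is a Riemannian metric on each chamber, smooth up to the boundary, and these metrics induce the same metric on common faces;
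\item every face of every chamber is totally geodesic;
\item the induced length metric on $X$ is locally CAT($-1$).
\end{enumerate}
In particular, the sectional curvature of each chamber is at most $-1$. A $C^2$-small perturbation of $g$ supported in the interiors of the chambers is again in $\M$ after a slight rescaling. All $C^k$ norms are maxima over the chambers.

We fix $g\in\M$. Geodesics, angles and unit vectors refer to $g$ unless they carry a prime. We write $A\lesssim B$ or $A=O(B)$ when $|A|\le cB$ for a constant $c$ depending only on $X$, $g$ and, later, $K$.

\begin{lemma}\label{geodesics}
\begin{enumerate}
\item A Riemannian geodesic of a chamber or of a face is a local geodesic of $X$. Each geodesic of $X$ of length at most one is a concatenation of a bounded number of such pieces.
\item The angle between two pieces issuing from $p$ is the minimum of $\pi$ and the distance between their directions in the piecewise spherical complex of unit tangent vectors at $p$.
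\item Every geodesic segment extends to a complete geodesic. A geodesic that arrives transversally at a wall can be continued into any other page, with the same tangential velocity.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the faces are totally geodesic, nearby points of an orthant are joined by a Riemannian geodesic in that orthant, whose interior lies in a single open face $S$. Near a point of $S$, the normal exponential maps of $S$ in the various orthants fit together and define a retraction onto $S$. It does not increase length, because $S$ is totally geodesic and the curvature is negative. So geodesics of $S$ are locally minimizing in $X$. By uniqueness of short geodesics, a short geodesic of $X$ meets each orthant of a chart in an interval. This gives (1).

Rescaling at $p$ produces a Euclidean polyhedral cone, which gives (2). This cone is CAT(0) and has no free faces, so every direction makes angle $\pi$ with some other direction \cite[II.5.10]{BH}. Together with (1) and (2), this gives (3).
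\end{proof}

\subsection{Geodesics that avoid $Z$}

The unit sphere bundle $SC$ of a chamber $C$ carries the Sasaki metric and the Liouville measure. An \emph{interior vector} is a unit vector based in the interior of a chamber. An \emph{extension} of such a vector $v$ is a geodesic ray with initial velocity $v$.

\begin{lemma}\label{regular}
There are constants $c_0,c_1$ such that the following hold for small $\delta>0$.
\begin{enumerate}
\item Let $v,v'$ be interior vectors at distance at most $\delta$ in $SC$. Suppose an extension $\gamma$ of $v$ stays at distance at least $c_1\delta$ from $Z$ during $[0,s]$, where $s\le1$. Then $v'$ has an extension $\gamma'$ with $d(\gamma(t),\gamma'(t))\le c_0\delta$ on $[0,s]$.
\item The set $B_\delta$ of interior vectors having an extension that comes within $\delta$ of $Z$ during $[0,1]$ has measure $O(\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
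(1) Work in $\wt X$, where the closed walls are convex. If $c_1/c_0$ is large, each point of $\gamma[0,s]$ is within $2c_0\delta$ of at most one wall. The times at which $\gamma$ is this close to a given wall form an interval, during which $\gamma$ crosses the wall at most once. Keep two pages that contain this part of $\gamma$ and discard the others. What remains of a tube around $\gamma$ is a Riemannian manifold whose geodesics are geodesics of $\wt X$. Its metric is $C^{1,1}$ in normal coordinates along the walls, because they are totally geodesic, and its curvature is bounded in terms of $g$ alone. The usual bound for Jacobi fields gives the claim, with $c_0$ depending only on that curvature bound.

(2) The $2\delta$-neighborhood of $Z$ has volume $O(\delta^2)$. If $v\in B_\delta$ is based outside it, an extension of $v$ spends time at least $\delta$ in this neighborhood before it first comes within $\delta$ of $Z$. Away from $Z$, geodesics from interior vectors cross the walls transversally. For $t\le1$, the multivalued time $t$ map therefore has boundedly many branches in both time directions, and each branch preserves the Liouville measure (compare \cite{BB}). Integrating over $t$ gives $\delta|B_\delta|\lesssim\delta^2$.
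\end{proof}

\subsection{Visual boundaries}

All metrics in $\M$ are bi-Lipschitz equivalent, so they give the same visual boundary $\partial^\infty\wt X$. For $\xi\in\partial^\infty\wt X$, let $b_\xi$ be a Busemann function decreasing towards $\xi$. For $\eta\ne\xi$, the Gromov product is given by
\[
2\langle\eta,\xi\rangle_x=b_\eta(x)+b_\xi(x)-\min(b_\eta+b_\xi).
\]
It vanishes exactly on the geodesic $(\eta,\xi)$. We use two standard consequences of comparison with the hyperbolic plane \cite{Bo,BH}. The first is
\begin{equation}\label{visual}
\cosh d\big(x,(\eta,\xi)\big)\le e^{\langle\eta,\xi\rangle_x}\le\frac1{\sin\frac12\angle_x(\eta,\xi)}.
\end{equation}
For the second, let $\alpha(t)$ be the angle at $c(t)$ between a geodesic $c$ and the ray to $\xi$. Then the right derivative of $b_\xi\circ c$ is $-\cos\alpha$, and
\begin{equation}\label{angle}
\alpha(t_2)-\alpha(t_1)\ge\int_{t_1}^{t_2}\sin\alpha\,dt\qquad(t_1\le t_2).
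\end{equation}
This expresses the inequality $(e^{b_\xi\circ c})''\ge e^{b_\xi\circ c}$.

\begin{proposition}\label{mobius}
Suppose $g'\in\M$ and $\ell_{g'}=\ell_g$. There is a continuous $\Gamma$-invariant function $u$ on $\wt X\times\partial^\infty\wt X$ such that $u(\cdot,\xi)-(b'_\xi-b_\xi)$ is constant for each $\xi$, and
\begin{equation}\label{usum}
u(x,\eta)+u(x,\xi)=2\langle\eta,\xi\rangle'_x-2\langle\eta,\xi\rangle_x\qquad(\eta\ne\xi).
\end{equation}
\end{proposition}

\begin{proof}
The two metrics give the same cross ratio
\[
\langle\eta,\xi\rangle_x+\langle\eta',\xi'\rangle_x-\langle\eta,\xi'\rangle_x-\langle\eta',\xi\rangle_x
\]
to every four distinct boundary points; see \cite{O92} and \cite[Section 5]{Bi}. Indeed, for fixed points of $\alpha,\beta\in\Gamma$ the cross ratio is computed from the limit of $\ell(\alpha^k\beta^k)-\ell(\alpha^k)-\ell(\beta^k)$, and such quadruples are dense. Put $\Delta=\langle\cdot,\cdot\rangle'_x-\langle\cdot,\cdot\rangle_x$. Equality of cross ratios says that
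\[
u(x,\xi)=\Delta(\xi,\eta)+\Delta(\xi,\eta')-\Delta(\eta,\eta')
\]
does not depend on the two auxiliary points $\eta,\eta'$. The stated properties follow from this formula.
\end{proof}

\subsection{The Pestov identity}

Let $N$ be a Riemannian $n$-manifold with curvature operator $R$ and geodesic vector field $\X$. Write $\Omega_m$ for the functions on $SN$ that are spherical harmonics of degree $m$ on each fiber, and $w_m$ for the $\Omega_m$-component of a function $w$. On $\Omega_m$ we have $\X=\X_++\X_-$, where $\X_\pm$ takes values in $\Omega_{m\pm1}$. Let $\nabla^v$ be the vertical gradient. Let $D$ be the horizontal gradient, which commutes with $w\mapsto w_m$, and let $\nabla^h$ be its component orthogonal to $\X$. For compactly supported $w\in\Omega_m$,
\begin{equation}\label{pestov}
(2m+n-1)\|\X_+w\|^2=(2m+n-3)\|\X_-w\|^2+\|\nabla^hw\|^2-(R\nabla^vw,\nabla^vw);
\end{equation}
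see \cite[Proposition 3.4]{PSU}. By approximation, this holds when the metric is $C^2$ and $w$ is Lipschitz. If the sectional curvature is at most $-1$, then on each fiber the integral of $-\langle R\nabla^vw,\nabla^vw\rangle$ is at least $m(m+n-2)$ times that of $w^2$.

\section{The Transport Equation}\label{sec:transport}

In this section, $g'\in\M$ has the same marked length spectrum as $g$, and $h=g'-g$ satisfies $\|h\|_{C^1}\le\eps$, where $\eps$ is small. We regard $h$ as the function $v\mapsto h(v,v)$ on unit vectors. Set $a=1/100$.

\begin{proposition}\label{linear}
There are a Borel function $f$ on the interior vectors of $X$ and a Borel vector field $V$ on the chambers, with $|f|+|V|\lesssim\eps$, such that the following hold.
\begin{enumerate}
\item If $\gamma\colon[0,t]\to X$ is a geodesic with $t\le1$ whose endpoints are interior to chambers, then
\begin{equation}\label{transport}
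f(\dot\gamma(t))-f(\dot\gamma(0))=-\frac12\int_0^th(\dot\gamma)\,ds+O(\eps^2).
\end{equation}
\item On each chamber $C$, we have $\|f-\langle V,\cdot\rangle\|_{L^2(SC)}\lesssim\eps^{1+a}$.
\end{enumerate}
\end{proposition}

The point of (2) is that the exponent is larger than one. We first show that, up to $O(\eps^2)$, the number $u(x,\xi)$ depends only on the initial direction of the ray from $x$ to $\xi$. This defines $f$. We then show that (\ref{transport}) persists for rays reflected in a wall, so that it holds on the double of a chamber. Finally, we smooth $f$ and apply the Pestov identity on the double.

\subsection{Comparing the Busemann functions}

\begin{lemma}\label{close}
Let $\gamma$ be a $g$-geodesic ray in $\wt X$ with endpoint $\xi$. The $g'$-angle between $\dot\gamma(0)$ and the $g'$-ray from $\gamma(0)$ to $\xi$ is $O(\eps)$.
\end{lemma}

\begin{proof}
We work in $(\wt X,g')$. First consider a broken geodesic ray along which $b'_\xi\to-\infty$. Suppose its turning angles add up to at most $\kappa$ on each subarc of length one, where $\kappa>0$ is small. Let $\alpha(t)$ be the angle between its forward direction and the ray to $\xi$. Along each segment, $\alpha$ satisfies (\ref{angle}). At a corner, the triangle inequality for angles shows that $\alpha$ drops by at most the turning angle.

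Suppose $\alpha(j)\ge4\kappa$. If $\alpha$ reaches $3\pi/4$ during $[j,j+1]$, then $\alpha(j+1)\ge3\pi/4-\kappa$. Otherwise $\alpha(j+1)\ge\alpha(j)+\sin3\kappa-\kappa\ge\alpha(j)+\kappa$. Thus, if $\alpha(0)\ge4\kappa$, then $\alpha>\pi/2$ from some time on, and $b'_\xi$ eventually increases. This is a contradiction, so $\alpha(0)<4\kappa$.

By Lemma \ref{geodesics}, $\gamma$ has a bounded number of pieces per unit length. Each piece lies in a chamber or face, where its $g'$-geodesic curvature is $O(\eps)$. At a break point, the spherical complexes of directions for $g$ and $g'$ are $(1+O(\eps))$-bi-Lipschitz, so the $g'$-angle between consecutive pieces is $\pi-O(\eps)$. Hence sufficiently fine $g'$-polygons inscribed in $\gamma$ satisfy the hypothesis above with $\kappa=O(\eps)$. Their initial directions converge to $\dot\gamma(0)$.
\end{proof}

\begin{lemma}\label{uprops}
The function $u$ of Proposition \ref{mobius} has the following properties.
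\begin{enumerate}
\item For each $\xi$, the function $u(\cdot,\xi)$ is $O(\eps)$-Lipschitz.
\item If $\gamma$ is a geodesic from $\eta$ to $\xi$, then $\frac d{dt}u(\gamma(t),\xi)=-\frac12h(\dot\gamma)+O(\eps^2)$ for almost every $t$, and $u(\gamma(t),\eta)+u(\gamma(t),\xi)=O(\eps^2)$ for every $t$.
\item $|u|\lesssim\eps$, and $|u(x,\xi)-u(x,\xi')|\lesssim\eps\big(\angle_x(\xi,\xi')+\eps\big)$.
\item Let $\gamma,\gamma'$ be rays ending at $\xi,\xi'$, with $d(\gamma(t),\gamma'(t))\le\delta$ for $t=0$ and for $t=s$, where $0<s\le1$. Then $|u(\gamma(0),\xi)-u(\gamma'(0),\xi')|\lesssim\eps(\delta/s+\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the interior of a chamber, $b_\xi$ and $b'_\xi$ are differentiable, and their gradients are opposite to the two rays to $\xi$. Lemma \ref{close} gives $|db'_\xi-db_\xi|\lesssim\eps$, which proves (1). Along $\gamma$, the same lemma gives
\[
\frac d{dt}b'_\xi(\gamma(t))=-|\dot\gamma|'\cos O(\eps)=-1-\tfrac12h(\dot\gamma)+O(\eps^2).
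\]
Away from the break points of $\gamma$, it also gives $\angle'(\eta,\xi)=\pi-O(\eps)$. Then $\langle\eta,\xi\rangle'_{\gamma(t)}=O(\eps^2)$ by (\ref{visual}). Now (2) follows from (\ref{usum}) and continuity.

For (3), first suppose $\alpha=\angle_x(\xi,\xi')\le\pi/2$, and extend the ray from $x$ to $\xi$ backwards to a point $\eta$. Then $\angle_x(\eta,\xi')\ge\pi-\alpha$, so by (\ref{visual}) the geodesic $(\eta,\xi')$ passes within $O(\alpha)$ of $x$. By (1) and (2),
\[
u(x,\eta)+u(x,\xi')=O(\eps\alpha+\eps^2),\qquad u(x,\eta)+u(x,\xi)=O(\eps^2).
\]
This proves the second estimate when $\alpha\le\pi/2$. At an interior point $x$ of a chamber, choose $\xi'$ perpendicular to both $\xi$ and $\eta$. Then $u(x,\xi)-u(x,\eta)=O(\eps)$, and so $u(x,\xi)=O(\eps)$. By continuity this holds for all $x$, and it also covers the case $\alpha>\pi/2$.

For (4), the ray from $\gamma(0)$ to $\xi'$ stays within $\delta$ of $\gamma'$ by convexity. At time $s$ it is therefore within $2\delta$ of $\gamma$, so $\angle_{\gamma(0)}(\xi,\xi')\lesssim\delta/s$. Now apply (1) and (3).
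\end{proof}

For an interior vector $v$ based at $x\in\wt X$, let $U(v)$ be the maximum of $u(x,\xi)$ over the endpoints $\xi$ of the extensions of $v$. This function is upper semicontinuous and $\Gamma$-invariant. Define
\[
f(v)=\tfrac12\big(U(v)-U(-v)\big).
\]
Then $f$ is odd. By Lemma \ref{uprops}(2) and (3),
\begin{equation}\label{germ}
f(v)=u(x,\xi)+O(\eps^2)\quad\text{for the endpoint $\xi$ of every extension of $v$.}
\end{equation}
Part (1) of Proposition \ref{linear} now follows from Lemma \ref{uprops}(2).

\subsection{The double of a chamber}

Fix a chamber $C$. Let $N$ be the manifold obtained by removing the corners of $C$ and gluing two copies of the result along the boundary. We call this common boundary the \emph{mirror}. Since it is totally geodesic, the metric of $N$ is $C^2$, and its curvature is bounded and at most $-1$. Geodesics of $N$ fold to billiard paths in $C$. We regard $f$ and $h$ as functions on both copies of $SC$, and hence almost everywhere on $SN$.

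\begin{lemma}\label{reflect}
Equation (\ref{transport}) holds along geodesics of $N$ of length at most one that cross the mirror once, transversally.
\end{lemma}

\begin{proof}
Let $p$ be the point of reflection, $w$ the tangential velocity there, and $A$ the page containing the billiard path. By thickness, there are two other pages $B$ and $E$ at $p$. For distinct pages $P,Q$, choose a complete geodesic that crosses from $P$ to $Q$ at $p$ with tangential velocity $w$. Let $u_{PQ}=u(p,\xi)$, where $\xi$ is its forward endpoint.

Two of these geodesics that leave through the same page make angle zero, so their values agree up to $O(\eps^2)$ by Lemma \ref{uprops}(3). The same is true of two that arrive through the same page: reverse them and use Lemma \ref{uprops}(2). Thus
\[
u_{AB}=u_{EB}+O(\eps^2)=u_{EA}+O(\eps^2).
\]
The geodesic from $A$ to $B$ can be chosen to contain the incoming half of the billiard path, and the one from $E$ to $A$ to contain the outgoing half. Apply Lemma \ref{uprops}(2) and (\ref{germ}) to each half.
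\end{proof}

For the rest of this section, set
\[
r=\eps^{1/8},\qquad\delta=r^4=\eps^{1/2}.
\]
Let $\mathcal U\subset SN$ consist of the vectors based at distance greater than $r/2$ from $Z$. For $v\in\mathcal U$, let $\omega(v)$ be the oscillation of $f$ on the interior vectors of the ball $B(v,\delta)\subset SN$.

\begin{lemma}\label{osc}
We have $\omega\lesssim\eps\delta/r$ on $\mathcal U$. Outside a set of measure $O(\delta)$, we have $\omega\lesssim\eps\delta$.
\end{lemma}

\begin{proof}
Consider the part of $B(v,2\delta)$ in one copy of $SC$. Its diameter in $SC$ is $O(\delta)$. Suppose one of its vectors has an extension that stays at distance at least $c\delta$ from $Z$ during $[0,s]$, where $c$ is a large constant. By Lemma \ref{regular}(1), Lemma \ref{uprops}(4) and (\ref{germ}), the oscillation of $f$ on this part is $O(\eps\delta/s)$. If $B(v,\delta)$ meets both copies, then $B(v,2\delta)$ contains a short orbit crossing the mirror transversally, and Lemma \ref{reflect} compares the two parts.

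We may always take $s=r/4$, which gives the first bound. We may take $s=1$ unless some copy meets $B(v,\delta)$ and its whole part of $B(v,2\delta)$ lies in $B_{c\delta}$. Such a part fills a definite proportion of the ball. By Fubini's theorem, the set of these $v$ has measure $O(|B_{c\delta}|)$, which is $O(\delta)$ by Lemma \ref{regular}(2).
\end{proof}

We now average $f$ at scale $\delta$. For $v\in\mathcal U$, put
\[
F(v)=\int_{SN}k(v,v')f(v')\,dv',\qquad k(v,v')=\frac{(\delta-d(v,v'))_+}{\int(\delta-d(v,v''))_+\,dv''}.
\]
The function $F$ is odd and locally Lipschitz. It satisfies $|F|\lesssim\eps$ and $|F-f|\le\omega$.

\begin{lemma}\label{smooth}
For every Borel set $A\subset\mathcal U$,
\[
\int_A|\nabla F|^2\lesssim\eps^2(|A|+r^2).
\]
Moreover, $\rho=\X F+\frac12h$ satisfies $\|\rho\|_{L^2(\mathcal U)}\lesssim\eps r^2$.
\end{lemma}

\begin{proof}
Since $\int k(v,v')\,dv'=1$, we may subtract $f(v)$ from $f(v')$ when differentiating $F$. Hence $|\nabla F|\lesssim\omega/\delta$. The first estimate follows from Lemma \ref{osc}, because $\delta/r^2=r^2$.

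The geodesic flow preserves volume and is locally $e^{O(|t|)}$-bi-Lipschitz. Therefore $(\X_v+\X_{v'})k=O(\delta^{1-2n})$, and
\[
\X F(v)=-\int(\X_{v'}k)(v,v')f(v')\,dv'+O(\omega(v)).
\]
By (\ref{transport}) and Lemma \ref{reflect}, along almost every orbit through $B(v,\delta)$ the function $f$ is a primitive of $-\frac12h$ plus $O(\eps^2)$. Integrating by parts along orbits gives
\[
\X F(v)=-\frac12\int k(v,v')h(v')\,dv'+O(\eps^2/\delta+\omega(v)).
\]
The last integral equals $h(v)+O(\eps\delta)$, except within distance $\delta$ of the mirror, where it equals $h(v)+O(\eps)$. Thus
\[
\|\rho\|_{L^2(\mathcal U)}\lesssim\eps\sqrt\delta+\eps^2/\delta+\eps\delta/r\lesssim\eps r^2.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{linear}}

It remains to prove (2). Let $\chi\colon N\to[0,1]$ vanish within distance $r$ of $Z$, equal one beyond distance $2r$, and satisfy $|\nabla\chi|\le1/r$. (If $Z$ is empty, $\chi=1$.) Write $\|w\|_\chi^2=\int\chi|w|^2$. The set $A$ of vectors over the support of $\nabla\chi$ has measure $O(r^2)$. So Lemma \ref{smooth} gives
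\begin{equation}\label{cutoff}
\big\||\nabla\chi|F\big\|_{L^2}\,\|DF\|_{L^2(A)}\lesssim\eps\cdot\eps r.
\end{equation}

Polarize (\ref{pestov}), and apply it to the pair $\chi F_m$, $F_m$. The terms in which a derivative falls on $\chi$ are $O(m\eps^2r)$ by (\ref{cutoff}). Put
\[
a_m=\|\X_+F_m\|_\chi,\qquad d_m^2=\frac{2m+n-1}{2m+n-3}.
\]
Dropping the nonnegative term involving $\nabla^h$, we obtain for $m\ge3$
\begin{equation}\label{beurling}
\|\X_-F_m\|_\chi\le d_ma_m+O(\eps\sqrt r),\qquad\|F_m\|_\chi^2\lesssim\frac{a_m^2+\eps^2r}m.
\end{equation}
The function $h$ has components only in degrees $0$ and $2$. For odd $m\ge3$, the component of degree $m+1$ of the equation $\X F=-\frac12h+\rho$ therefore reads $\X_+F_m+\X_-F_{m+2}=\rho_{m+1}$. With Lemma \ref{smooth} and (\ref{beurling}), this gives
\begin{equation}\label{chain}
a_m\le d_{m+2}\,a_{m+2}+O(\eps\sqrt r).
\end{equation}

Let $q=\lceil r^{-1/3}\rceil$. We have $\sum_ma_m^2\le\sum_m\|DF_m\|_\chi^2=\|DF\|_\chi^2\lesssim\eps^2$. Hence there is an odd $q'\in[q,2q]$ with $a_{q'}\lesssim\eps q^{-1/2}$. Also,
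\[
d_j^4\le\frac{2j+n-1}{2j+n-5},
\]
and the product of these bounds over odd $j$ telescopes. So the product of the $d_j$ over odd $j$ with $5\le j\le q'$ is $O(q^{1/4})$. Iterating (\ref{chain}) up to $q'$ gives, for odd $m$ with $3\le m\le q$,
\[
a_m\lesssim q^{1/4}\big(\eps q^{-1/2}+q\,\eps\sqrt r\big)\lesssim\eps r^{1/12}.
\]
The components of degree greater than $q$ have total squared norm at most $q^{-2}\|\nabla^vF\|_\chi^2\lesssim\eps^2r^{2/3}$. The even components vanish. By (\ref{beurling}),
\[
\|F-F_1\|_\chi\lesssim\eps r^{1/12}\sqrt{\log q}\lesssim\eps^{1+a},
\]
because $r^{1/12}=\eps^{1/96}$.

Finally, $|f-F|\lesssim\eps r^3$ on $\mathcal U$, and $|f|\lesssim\eps$ on the set $\{\chi<1\}$, which has measure $O(r^2)$. Thus $f$ lies within $O(\eps^{1+a})$ of $\Omega_1$ in $L^2(SC)$. Define $V$ by $f_1=\langle V,\cdot\rangle$. \qed

\section{The Iteration}\label{sec:iteration}

Call a vector field $Y$ on $X$ \emph{admissible} if it is smooth on each closed chamber, tangent to all faces, and its restrictions agree on common faces. Its flow is an isotopy of $X$ that acts smoothly on each chamber. Pulling back by this flow preserves $\M$ and the marked length spectrum.

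Set $\theta=a/10$ and $b=a/5$. Let $K=K(n,\theta)$ be the integer given by Lemma \ref{interp} of the Appendix. Say that $g'\in\M$ is \emph{$\eps$-near} if
\[
\ell_{g'}=\ell_g,\qquad\|g'-g\|_{C^1}\le\eps,\qquad\|g'-g\|_{C^K}\le\eps^{-1}.
\]

\begin{proposition}\label{step}
For all sufficiently small $\eps$, the following holds. If $g'$ is $\eps$-near, there is an admissible field $Y$ with $\|Y\|_{C^1}\le\eps^{1/2}$ whose time one map $\phi$ makes $\phi^*g'$ an $\eps^{1+b}$-near metric.
\end{proposition}

The field $V$ of Proposition \ref{linear} is only measurable. We replace it on each chamber by a smooth field $W$, using the fact that a vector is determined by its components along $n$ independent geodesics. This avoids solving a boundary value problem at the corners. We then show that $W$ almost cancels $h=g'-g$ and is almost admissible.

\subsection{A smooth field on each chamber}

Let $g'$ be $\eps$-near, and let $f$ and $V$ be as in Proposition \ref{linear}.

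\begin{lemma}\label{W}
On each chamber $C$ there is a smooth vector field $W$ such that
\[
\|f-\langle W,\cdot\rangle\|_{L^1(SC)}\lesssim\eps^{1+a},\qquad\|W\|_{C^k}\lesssim\eps+\|h\|_{C^k}\quad(0\le k\le K).
\]
\end{lemma}

\begin{proof}
By a partition of unity, it suffices to construct $W$ near a given point $p\in C$, possibly a corner. The tangent cone at $p$ has nonempty interior. So in a convex neighborhood of $p$ we can choose small interior balls $Q_1,\dots,Q_n$ and a neighborhood $O$ of $p$, separated from these balls, with the following property. For all $q_i\in Q_i$ and $x\in O$, the final velocities of the segments $[q_i,x]$ form a basis of $T_xC$, uniformly. These choices depend only on $g$.

Write $v^-(q,x)$ and $v^+(q,x)$ for the initial and final velocities of $[q,x]$. Both maps send the volume of $Q_i\times O$ to a measure bounded by a multiple of the Liouville measure. Put $e_0=f-\langle V,\cdot\rangle$. By Proposition \ref{linear}(2), we can choose $q_i\in Q_i$ so that
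\[
\int_O\big(|e_0(v^-(q_i,x))|+|e_0(v^+(q_i,x))|\big)\,dx\lesssim\eps^{1+a}.
\]
Define $W$ on $O$ by the $n$ linear equations
\[
\langle W(x),v^+(q_i,x)\rangle=\langle V(q_i),v^-(q_i,x)\rangle-\frac12\int_{[q_i,x]}h.
\]
The segments depend smoothly on $x$ up to the boundary, and $|V(q_i)|\lesssim\eps$. This gives the $C^k$ bounds. Comparing with (\ref{transport}) gives $\|W-V\|_{L^1(O)}\lesssim\eps^{1+a}$.
\end{proof}

Put $e=f-\langle W,\cdot\rangle$ and $T=h+\Lie_Wg$. Since $\X\langle W,\cdot\rangle=\frac12\Lie_Wg$, equation (\ref{transport}) shows that along a geodesic of length at most one in a chamber, $e$ is a primitive of $-\frac12T$ plus $O(\eps^2)$.

\begin{lemma}\label{residual}
On each chamber, $\|T\|_{C^1}\lesssim\eps^{1+a-\theta}$.
\end{lemma}

\begin{proof}
Let $\psi$ be a smooth function on $SC$ supported over the interior of $C$. Localize to convex charts and integrate by parts along orbits. This gives
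\[
\Big|\int_{SC}T\psi\Big|\lesssim\big(\|e\|_{L^1}+\eps^2\big)\|\psi\|_{C^1}\lesssim\eps^{1+a}\|\psi\|_{C^1}.
\]
Taking $\psi$ quadratic on the fibers, we get $\|T\|_*\lesssim\eps^{1+a}$, where $\|\cdot\|_*$ is the weak norm of Lemma \ref{interp}. Since $\|T\|_{C^{K-1}}\lesssim\eps^{-1}$, that lemma gives the claim.
\end{proof}

\subsection{Matching along the walls}

Along a wall, write the field of a page $A$ as $W_A^t+W_A^\nu\,\nu_A$. Here $W_A^t$ is tangent to the wall and $\nu_A$ is the inward unit normal. We call $W_A^\nu$ and $W_A^t-W_B^t$ the \emph{defects} of $W$.

\begin{lemma}\label{defects}
The defects of $W$ have $C^2$ norm $O(\eps^{1+a/2-\theta})$ on the closed walls.
\end{lemma}

\begin{proof}
Work in a chart, and let $A\ne B$ be pages of a wall. Let $\gamma$ cross from $A$ to $B$ at $p=\gamma(0)$, with tangential velocity $w$, where $|w|<1$. At $p$, the function $\langle W,\dot\gamma\rangle$ jumps by
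\[
J(p,w)=\langle W_B^t-W_A^t,w\rangle+\sqrt{1-|w|^2}\,(W_A^\nu+W_B^\nu).
\]
Let $\tau=\eps^{a/2}$. If $d(p,Z)\ge c\tau$, where $c$ is a large constant, then $\gamma$ meets no other wall during $[-\tau,\tau]$. For $0<t\le\tau$, equation (\ref{transport}) then gives
\[
|J(p,w)|\le|e(\dot\gamma(t))|+|e(\dot\gamma(-t))|+O(\|T\|_{C^0}+\eps^2).
\]
In the coordinates $(p,w,t)$, the Liouville measure is $dp\,dw\,dt$. We average over $t$ and integrate in $p$ and $w$. The excluded points $p$ form a set of measure $O(\tau)$, on which $|J|\lesssim\eps$. Thus
\[
\iint|J|\,dp\,dw\lesssim\eps^{1+a}/\tau+\|T\|_{C^0}+\eps^2+\eps\tau\lesssim\eps^{1+a/2}.
\]
The coordinates of $w$ and the function $\sqrt{1-|w|^2}$ are linearly independent. So $W_B^t-W_A^t$ and $W_A^\nu+W_B^\nu$ are $O(\eps^{1+a/2})$ in $L^1$, for every pair of pages. Since there are at least three pages, each $W_A^\nu$ obeys the same bound. The defects are $O(\eps^{-1})$ in $C^K$, so Lemma \ref{interp}, applied on the wall, finishes the proof.
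\end{proof}

\subsection{Proof of Proposition \ref{step}}

Let $S$ be the smoothing operator of Lemma \ref{interp}, applied on each chamber. Let $P$ be the operator of Lemma \ref{project}. The field $Y=PSW$ is admissible.

By Lemma \ref{interp}, $\|h\|_{C^3}\lesssim\eps^{1-\theta}$ and $\|SW-W\|_{C^3}\lesssim\eps^2$. Lemmas \ref{W}, \ref{residual} and \ref{defects} then give
\[
\|Y\|_{C^3}\lesssim\eps^{1-\theta},\qquad\|Y\|_{C^{K+1}}\lesssim\eps^{-1-\theta},\qquad\|h+\Lie_Yg\|_{C^1}\lesssim\eps^{1+a/2-\theta}.
\]
Let $\phi_t$ be the flow of $Y$ and $\phi=\phi_1$. Taylor's formula gives
\[
\phi^*g'-g=h+\Lie_Yg+\int_0^1\phi_t^*\big(\Lie_Yh+(1-t)\Lie_Y\Lie_Yg\big)\,dt.
\]
The integral is $O(\eps^{2-2\theta})$ in $C^1$. Hence $\|\phi^*g'-g\|_{C^1}\lesssim\eps^{1+a/2-\theta}$.

Since $Y$ and $g'$ are bounded in $C^1$, the tame estimates for flows and compositions \cite{Hm} give
\[
\|\phi^*g'-g\|_{C^K}\lesssim1+\|h\|_{C^K}+\|Y\|_{C^{K+1}}\lesssim\eps^{-1-\theta}.
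\]
We have $\theta<b<a/2-\theta$. So for small $\eps$ the implied constants are absorbed, and $\phi^*g'$ is $\eps^{1+b}$-near. \qed

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Take $\eps<1$ small enough for Proposition \ref{step}. Then the metric $g'$ of the theorem is $\eps$-near. Applying the proposition repeatedly gives admissible fields $Y_1,Y_2,\dots$, with time one maps $\phi^{(1)},\phi^{(2)},\dots$, such that $\sum_j\|Y_j\|_{C^1}<\infty$. The compositions $\Phi_j=\phi^{(1)}\circ\dots\circ\phi^{(j)}$ satisfy
\[
\|\Phi_j^*g'-g\|_{C^1}\le\eps^{(1+b)^j}.
\]
They converge uniformly, and their bi-Lipschitz constants as maps $(X,g)\to(X,g')$ tend to one. Their limit is therefore an isometry. Concatenating the flows of the $Y_j$ gives an isotopy from the identity to this limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The length of each class depends continuously on the metric. So the metrics with a given marked length spectrum form a closed subset of the separable metrizable space $\M$. By Theorem \ref{main}, each isometry class is open in this subset, which proves (1).

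In (2), the length of each class is a continuous function along the path with values in a countable set, and so it is constant. The path therefore lies in one of the subsets above. Being connected, it lies in one isometry class.
\end{proof}

\section{Appendix}

We prove the two lemmas used in Section \ref{sec:iteration}. The first collects standard smoothing and interpolation estimates in the form we need. For a tensor field $T$ on a compact manifold with corners, let $\|T\|_*$ be the supremum of $\int\langle T,\psi\rangle$ over smooth fields $\psi$ supported in the interior with $\|\psi\|_{C^1}\le1$. Note that $\|T\|_*\lesssim\|T\|_{L^1}$.

\begin{lemma}\label{interp}
Given $n$ and $\theta>0$, there is $K$ such that the following holds on any compact manifold with corners of dimension at most $n$. For small $\eps$, there is a linear operator $S$ on tensor fields, bounded on $C^3$ uniformly in $\eps$, with
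\[
\|ST\|_{C^{K+1}}\lesssim\eps^{-\theta}\|T\|_{C^K},\qquad\|ST-T\|_{C^3}\lesssim\eps^3\|T\|_{C^{K-1}}.
\]
Moreover, if $\|T\|_{C^{K-1}}\lesssim\eps^{-1}$, then $\|T\|_{C^3}\lesssim\eps^{-\theta}\|T\|_*+\eps^2$.
\end{lemma}

\begin{proof}
By a partition of unity, we may work in an orthant. Choose a smooth function $\zeta$ with compact support in the open positive orthant, with integral one and with vanishing moments of orders $1,\dots,K$. Put $ST(x)=\int\zeta(y)T(x+\tau y)\,dy$. Then
\begin{gather*}
\|ST\|_{C^{K+1}}\lesssim\tau^{-1}\|T\|_{C^K},\qquad\|ST-T\|_{C^3}\lesssim\tau^{K-4}\|T\|_{C^{K-1}},\\
\|ST\|_{C^3}\lesssim\tau^{-n-4}\|T\|_*.
\end{gather*}
Take $\tau=\eps^{\theta/(n+4)}$ and $K\ge4+3(n+4)/\theta$.
\end{proof}

\begin{lemma}\label{project}
There is a linear operator $P$ that takes a smooth vector field $W$ on the disjoint union of the chambers to an admissible field. It is bounded on every $C^k$, and $\|PW-W\|_{C^2}$ is at most a constant times the largest $C^2$ norm of a defect of $W$.
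\end{lemma}

\begin{proof}
By a partition of unity, we may work in a chart that is the intersection of $O_L$ with a box centered at the origin. For a maximal simplex $\sigma$, regard the field on $O_\sigma$ as a function $W_\sigma$ with values in $\R^{n-k}\times\R^J$. For each $\tau\in L\cup\{\varnothing\}$, choose a maximal simplex $\sigma(\tau)\supset\tau$, and let $\pi_\tau$ be the coordinate projection onto $O_\tau$. Define
\[
\overline W=\sum_\tau\ \sum_{\tau'\subset\tau}(-1)^{|\tau\setminus\tau'|}\,W_{\sigma(\tau)}\circ\pi_{\tau'}.
\]
This is a single function on the chart, smooth on each orthant. On $O_\sigma$, the inner sum vanishes unless $\tau\subset\sigma$. If each $\sigma(\tau)$ is replaced by $\sigma$, inclusion--exclusion turns the total into $W_\sigma$. So $\|\overline W-W_\sigma\|_{C^2(O_\sigma)}$ is controlled by the norms $\|W_{\sigma(\tau)}-W_\sigma\|_{C^2(O_\tau)}$, for $\tau\subset\sigma$.

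Thickness holds at all points of the chart, so the link of every simplex of $L$ is connected when it has positive dimension. Hence $\sigma$ and $\sigma(\tau)$ are joined by a chain of maximal simplices containing $\tau$, in which consecutive orthants share a wall. These norms are therefore controlled by the defects.

Finally, for each $j\in J$, subtract from the $j$-th component of $\overline W$ its value at the point obtained by setting $x_j=0$. The subtracted term is controlled by the normal defects and the preceding estimate. The resulting field is tangent to every orthant, and we take it to be $PW$.
\end{proof}

\end{document}
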